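\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage[noadjust]{cite}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{lem*}{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathbf{A}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cS}{\mathcal{S}}
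\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\vx}{\mathsf{x}}
\newcommand{\vz}{\mathsf{z}}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\SLA}{SLA}
\DeclareMathOperator{\BLP}{BLP}
\DeclareMathOperator{\AIP}{AIP}
\DeclareMathOperator{\CLAP}{CLAP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\mul}{mul}
\DeclareMathOperator{\mal}{mal}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Singleton Hierarchies: A Polynomial Level Lower Bound\\ for Tractable CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The candidates for a uniform polynomial-time algorithm for tractable Constraint Satisfaction Problems (CSPs) are built from consistency checks and from linear, semidefinite, and integer relaxations, strengthened by higher levels and by singleton steps. We show that none of them is such an algorithm. For every odd prime $p$, we give a Mal'tsev template with at most $2p^5$ elements and relations of arity at most three that is not solved by level $k$ of the combined Lasserre and affine integer hierarchy under $t$ nested singleton steps, unless $(t+2)k\geq 2p/3$. In particular, cohomological $k$-consistency needs $k=\Omega(d^{1/5})$ on Mal'tsev templates of size $d$.

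Our certificates of failure can be viewed as the skeletal matrices of Ciardo and \v{Z}ivn\'y~[SICOMP'23]. We obtain a whole skeleton from a single integer solution, and we obtain that solution from the $p$-torsion in the homotopy groups of the $3$-sphere.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{Uniform algorithms}
For a finite relational structure $\A$, called the template, $\CSP(\A)$ is the problem of deciding whether a given structure $\X$ maps homomorphically to $\A$. Bulatov~\cite{Bulatov17} and Zhuk~\cite{Zhuk20} proved that each such problem is in P or NP-complete. Both of their algorithms treat $\A$ as a constant, and neither runs in time polynomial in its size.

A \emph{uniform} algorithm would receive both $\X$ and $\A$, run in time polynomial in their total size, and answer correctly whenever $\A$ is on the tractable side of the dichotomy. Finding one is among the main questions left by the dichotomy theorem~\cite{Zhuk25,BHZ26,BW26}. It is open already for templates with a Mal'tsev polymorphism~\cite{BW26}, as the algorithm of Bulatov and Dalmau~\cite{BD06} has to be given the polymorphism.

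\paragraph{Relaxations, levels, and singletons}
The candidates proposed so far come from a short list of ingredients, described by Barto, Hadek, and Zhuk~\cite{BHZ26}. There are four basic relaxations: arc consistency, linear programming ($\BLP$), semidefinite programming, and affine integer programming ($\AIP$). They can be run together, as in $\BLP+\AIP$~\cite{BGWZ20}, and they can be strengthened in two ways. The $k$-th \emph{level} of a relaxation works with assignments to $k$ variables at a time. The \emph{singleton} version pins a local assignment, runs the relaxation, discards the assignment if the run fails, and repeats.

Levels give the hierarchies of~\cite{BGWZ20,CZ23minions,CZ24sda,DO24}. Singleton steps give $\CLAP$~\cite{CZ23clap} and singleton $\BLP+\AIP$~\cite{Zhuk25}. Using both gives the cohomological $k$-consistency algorithm of \'O~Conghaile~\cite{OC22}. Whether some combination of these ingredients is a uniform algorithm is an active line of research; see~\cite[Section~1.2]{Zhuk25}, \cite[Section~16]{Bodirsky26}, and~\cite{BHZ26}.

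\paragraph{Known limitations}
Lichter and Pago~\cite{LP25} found a Mal'tsev template on which $\CLAP$ and all constant levels of several affine hierarchies fail. Cohomological consistency refutes their instances. An example suggested by Kompatscher, based on the dihedral group of order eight, defeats singleton $\BLP+\AIP$~\cite{Zhuk25}. It was hoped that this example would defeat every reasonable combination of the ingredients, but the second level of $\AIP$ solves it~\cite{BHZ26}. Lower bounds for the cohomological algorithm on NP-complete templates, random instances, and approximate graph colouring appear in~\cite{LP25,CN25,CGP26}.

The closest earlier result is due to Gkantzounis~\cite{Gk26}, who showed that no fixed level of cohomological equivalence, the counterpart of cohomological consistency for isomorphism, decides graph isomorphism. Our concern is with tractable templates, and with how fast the level has to grow with their size.

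\paragraph{Contributions}
We make three contributions.

\smallskip\noindent\textbf{(1) Lower bound}\quad
We consider an algorithm $\SLA_{k,t}$ that runs level $k$ of the \textbf{L}asserre and \textbf{A}ffine integer relaxations together, inside $t$ nested \textbf{S}ingleton steps. It subsumes all the candidates above. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} show that it needs $(t+2)k=\Omega(d^{1/5})$ to solve the Mal'tsev templates of size $d$, even those whose relations have arity at most three. As level $k$ involves about $|X|^k$ unknowns, none of these candidates is a uniform polynomial-time algorithm, and polylogarithmic levels do not suffice either. To our knowledge, this is the first lower bound on the level that is polynomial in the size of a tractable template for an algorithm using both levels and singletons.

\smallskip\noindent\textbf{(2) Skeletons}\quad
Our certificates resemble those in the analysis of $\CLAP$ by Ciardo and \v{Z}ivn\'y~\cite{CZ23clap}. There, the runs of a singleton algorithm are recorded as the columns of a \emph{skeletal} matrix, and this record can be transported along any map that commutes with minors. They transport it to polymorphisms in order to prove that an algorithm succeeds. We build solutions over a system of groups, which can be viewed as the columns of skeletal matrices, and transport them to an unsatisfiable instance. The Skeleton Lemma (Lemma~\ref{lem:skeleton}) shows that, over groups, one integer solution generates all the columns.

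\smallskip\noindent\textbf{(3) Solutions from homotopy theory}\quad
It remains to find that one solution. Our instance asks to extend a map from the boundary of a $(2p+1)$-dimensional cube to the sphere $S^3$. The labels at $r$ points of the cube range over a space of dimension $3r$. When $3r<2p$, this is too small to carry an obstruction, and a signed solution of level $r$ exists. A Mal'tsev operation on a small domain nevertheless detects the obstruction, through the quotient $(e^p-e)/p$ of Fermat's little theorem.

Signed combinations of maps, compared at $r$ points at a time, are the subject of Podkorytov's work on finite-order homotopy invariants~\cite{Podkorytov12,Podkorytov23}. Our induction on the number of points follows the pattern of Weiss's manifold calculus~\cite{Weiss99}. We do not use results from either theory.

\medskip
Section~\ref{sec:prelims} fixes notation and quotes two classical theorems. The algorithm, the template, and the main result are stated in Section~\ref{sec:main}. Sections~\ref{sec:skeleton}--\ref{sec:signed} develop the three parts of the proof, and Section~\ref{sec:proof} assembles them.

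\section{Preliminaries}
\label{sec:prelims}

Throughout, $p$ is an odd prime and $m=2p+1$. We write $\Z_{p^2}$ for the integers modulo $p^2$ and $\Z_{(p)}$ for the rationals with denominator prime to $p$. For a commutative ring $R$ and a set $\Omega$, $R[\Omega]$ is the free $R$-module with basis $\Omega$. The \emph{mass} of an element is the sum of its coefficients. Maps between sets are extended linearly without comment.

\paragraph{CSPs}
A \emph{partial homomorphism} from $\X$ to $\A$ with domain $U\subseteq X$ is a map $U\to A$ that satisfies every constraint of $\X$ whose variables lie in $U$. A \emph{Mal'tsev polymorphism} of $\A$ is an operation $\mal:A^3\to A$ that preserves all relations of $\A$ and satisfies $\mal(a,a,b)=\mal(b,a,a)=b$. If $\A$ has one, then $\CSP(\A)$ is in P~\cite{BD06}.

\paragraph{Polynomials}
A \emph{form} is a homogeneous polynomial. If a polynomial $g$ over $\F_p$ has degree at most $p-1$ and $g^{\mathrm{top}}$ is its homogeneous part of degree $p-1$, then
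\begin{align}
\label{eq:powersum}
\sum_{i\in\F_p}g(w+iu)=-g^{\mathrm{top}}(u)\qquad\text{for all vectors }u,w.
\end{align}
The next lemma is a version of the standard local characterisation of Reed--Muller codes (cf.~\cite{KR06}). It is proved in Appendix~\ref{app:forms}.

\begin{lem}
\label{lem:forms}
A function $g:\F_p^N\to\F_p$ is given by a form of degree $p-1$ if and only if $g(u)+\sum_{i\in\F_p}g(w+iu)=0$ for all $u,w\in\F_p^N$.
\end{lem}

Forms of degree at most $p$ are determined by their values on $\F_p^N$. Indeed, among the monomials of degree $p$ only the powers $y^p$ fail to be reduced, and they reduce to distinct monomials of degree one.

\paragraph{Topology}
We use the basic theory of simplicial sets~\cite{May67}. In particular, simplicial groups are Kan complexes, and the homotopy groups of a simplicial module are the homology groups of its chain complex. We call a simplicial module \emph{acyclic} if they all vanish. Let $Y$ be the singular simplicial set of $S^3$, with a base point~$*$.

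Let $D=[0,1]^m$. A \emph{grid triangulation} $\D$ of $D$ is the $m$-th power of a directed path with $L$ edges, for some $L$. Its simplices subdivide the cubes of side $1/L$, and $\partial\D$ denotes the subcomplex that triangulates $\partial D$. A simplicial map defined on $\D$ amounts to an assignment to the nondegenerate simplices that commutes with faces. A continuous map $g$ from a subcomplex of $\D$ to $S^3$ induces a simplicial map to $Y$, also denoted by $g$.

Let $\SP^j$ denote the $j$-th symmetric product. We need the following results.

\begin{thm}[\cite{Nakaoka57}]
\label{thm:nakaoka}
The space $\SP^p(S^3)$ is $2$-connected, and the inclusion of $S^3$ induces an isomorphism on $H_3(\,\cdot\,;\Z)$. For $3<i\leq 2p+1$, the group $H_i(\SP^p(S^3);\F_p)$ is nonzero if and only if $i=2p+1$.
\end{thm}

\begin{thm}[Relative Hurewicz theorem modulo torsion prime to $p$~\cite{Serre53}]
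\label{thm:serre}
Let $(K,K')$ be a pair of $2$-connected CW complexes with finitely generated homology groups. If $H_i(K,K';\F_p)=0$ for $i<n$, then the image of $\pi_n(K,K')$ spans $H_n(K,K';\F_p)$.
\end{thm}

Section~\ref{sec:signed} and Appendix~\ref{app:vanishing} use sheaf cohomology with compact supports, denoted by $H^*_c$, for which we refer to~\cite{Iversen86}.

\section{The SLA algorithm}
\label{sec:main}

\begin{defn}
A \emph{$k$-family} $\cS$ on a finite set $X$ assigns to each $U\subseteq X$ with $|U|\leq k$ a finite set $\cS(U)$ of maps with domain $U$, and is closed under restriction. An \emph{$R$-solution} of $\cS$ is a collection of elements $\lambda_U\in R[\cS(U)]$ of mass one such that $\lambda_U$ restricts to $\lambda_{U'}$ whenever $U'\subseteq U$.

An $\R$-solution $\mu$ with nonnegative coefficients is a \emph{Lasserre solution} if the following matrix is positive semidefinite. Its rows and columns are indexed by the members of $\cS$ whose domains have size at most $k/2$. The entry at $\sigma\in\cS(U)$, $\sigma'\in\cS(U')$ is the probability that a sample from $\mu_{U\cup U'}$ extends both $\sigma$ and $\sigma'$.
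\end{defn}

For a member $\sigma$ of $\cS$, let $\cS[\sigma]$ be the subfamily of the members that agree with $\sigma$ wherever both are defined.

\begin{defn}
\label{def:stable}
A $k$-family $\cS$ is \emph{$0$-stable} if it has a Lasserre solution $\mu$ and a $\Z$-solution $\lambda$ with $\supp(\lambda_U)\subseteq\supp(\mu_U)$ for all $U$. It is \emph{$(t+1)$-stable} if it has a nonempty subfamily $\cS'$ such that $\cS'[\sigma]$ is $t$-stable for every member $\sigma$ of $\cS'$.

For $k\geq 3$ and $t\geq 0$, the algorithm $\SLA_{k,t}$ \emph{accepts} an instance $\X$ of $\CSP(\A)$ if the $k$-family of all partial homomorphisms from $\X$ to $\A$ is $t$-stable.
\end{defn}

A family that contains a $t$-stable family is $t$-stable. Hence, the largest $\cS'$ in Definition~\ref{def:stable} is found by the usual pruning loop. Every satisfiable instance is accepted, and we say that $\SLA_{k,t}$ \emph{solves} $\CSP(\A)$ if no other instance is. We allow the semidefinite programs to be solved exactly, which only strengthens a lower bound.

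\begin{example}
\label{ex:cohomological}
Cohomological $k$-consistency~\cite{OC22} accepts if there is a nonempty $k$-family $\cS'$ of partial homomorphisms in which every $\sigma\in\cS'(U)$ has two properties: it extends within $\cS'$ to any further variable if $|U|<k$, and some $\Z$-solution $\lambda$ of $\cS'$ has $\lambda_U=\sigma$. A $\Z$-solution of $\cS'[\sigma]$ witnesses both. So this algorithm accepts whenever $\SLA_{k,1}$ does.

Likewise, on templates of arity at most three and up to a constant factor in $k$, acceptance by $\SLA_{k,1}$ implies acceptance by $\CLAP$, by singleton $\BLP+\AIP$, and by the $k$-th levels of the hierarchies in~\cite{BGWZ20,CZ23minions,CZ24sda,DO24}.
\end{example}

\begin{rem}
\label{rem:skeletal}
A matrix is \emph{skeletal}~\cite{CZ23clap} if, for each nonzero row $j$, some column is the $j$-th unit vector. A family is $1$-stable exactly when it has a nonempty list of pairs $(\mu^i,\lambda^i)$, each witnessing $0$-stability, such that the matrix with columns $\mu^i_U$ is skeletal for every $U$. In one direction, list one pair for each $\cS'[\sigma]$. In the other, let $\cS'$ be the union of the supports of the $\mu^i$.
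\end{rem}

\paragraph{The template}
For a triple $\ba=(a,a',a'')$, write $[\ba]=a-a'+a''$. The integer polynomial $[\ba]^p-a^p+a'^p-a''^p$ is divisible by $p$ and vanishes when $a=a'$. So there is an integer form $G$ of degree $p-1$ with
\begin{align}
\label{eq:G}
[\ba]^p-a^p+a'^p-a''^p=p\,(a-a')\,G(\ba).
\end{align}
The left-hand side also vanishes when $a'=a''$, and therefore so does $G$. For $a,z\in\F_p$, the expressions $a^p$ and $pz$ are well defined in $\Z_{p^2}$.

\begin{defn}
\label{def:template}
The domain of $\A_p$ is the disjoint union of the following \emph{sorts}: $B=\Z_{p^2}$, $Z=\F_p^3$, and copies $Z_0,\dots,Z_p$ of $\F_p^4$. Its relations are equality, all one-element unary relations, and
\begin{align*}
\mathsf{Add}&=\{(x_1,x_2,x_1+x_2)\}&&\subseteq B^3,\\
\mathsf{Link}&=\{((a,b,z),x_1,x_2):x_1\equiv a,\ x_2\equiv b \pmod p\}&&\subseteq Z\times B^2,\\
\mathsf{Lin}&=\{((a,b_1,z_1),(a,b_2,z_2),(a,b_1+b_2,z_1+z_2))\}&&\subseteq Z^3,\\
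\mathsf{Diag}&=\{((a,a,z),x):pz=a^p-x\text{ in }\Z_{p^2}\}&&\subseteq Z\times B,\\
\mathsf{Start}&=\{((a,b,z),(a,c,b,z))\}&&\subseteq Z\times Z_0,\\
\mathsf{Step}_j&=\{((a,c,b,z_1),(c+ja,b,z_2),(a,c,b,z_1+z_2))\}&&\subseteq Z_j\times Z\times Z_{j+1},\\
\mathsf{End}&=\{(a,c,b,0)\}&&\subseteq Z_p,
\end{align*}
where $0\leq j<p$ and the letters range over all possible values.
\end{defn}

The domain has $p^2+p^3+(p+1)p^4\leq 2p^5$ elements, and the relations have $O(p^6)$ tuples in total.

\begin{prop}
\label{prop:maltsev}
$\A_p$ has a Mal'tsev polymorphism.
\end{prop}
\begin{proof}
Let $G_j(\ba,\bc)=G(\ba)+\sum_{i=0}^{j-1}G(\bc+i\ba)$. Given three elements of one sort, collect their coordinates into triples $\bx$, or $\ba,\bb,\bz$, or $\ba,\bc,\bb,\bz$. The operation $\mal$ returns
\begin{align*}
&[\bx]&&\text{on }B,\\
&\big([\ba],[\bb],[\bz]+G(\ba)(b-b')\big)&&\text{on }Z,\\
&\big([\ba],[\bc],[\bb],[\bz]+G_j(\ba,\bc)(b-b')\big)&&\text{on }Z_j.
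\end{align*}
On arguments of mixed sorts, it returns the third if the first two are equal, and the first otherwise. The factor $b-b'$ vanishes when the first two arguments agree, and $G$ and $G_j$ vanish when the last two do. So the Mal'tsev identities hold, and equality and the one-element relations are preserved.

In the other relations each coordinate lies in a single sort. Preservation of $\mathsf{Add}$ and $\mathsf{Link}$ is immediate, and $\mathsf{Lin}$ is preserved because $G(\ba)(b-b')$ is linear in $\bb$. For $\mathsf{Diag}$, equation~\eqref{eq:G} gives
\[
p\big([\bz]+G(\ba)(a-a')\big)=(a^p-a'^p+a''^p)-[\bx]+p(a-a')G(\ba)=[\ba]^p-[\bx].
\]
For $\mathsf{Start}$, $\mathsf{Step}_j$, and $\mathsf{End}$ we use, respectively, that $G_0=G$, that $G_{j+1}=G_j+G(\bc+j\ba)$, and that $G_p=0$ over $\F_p$ by~\eqref{eq:powersum}.
\end{proof}

We can now state our main result.

\begin{thm}
\label{thm:main}
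Let $p$ be an odd prime, $k\geq3$, and $t\geq0$. If $3(t+2)k<2p$, then $\SLA_{k,t}$ accepts an unsatisfiable instance of $\CSP(\A_p)$.
\end{thm}

\begin{cor}
\label{cor:main}
For every $d\geq486$ there is a template with at most $d$ elements, relations of arity at most three, and a Mal'tsev polymorphism, whose CSP is not solved by $\SLA_{k,t}$ whenever $(t+2)k\leq d^{1/5}/4$. In particular, it is not solved by cohomological $k$-consistency for $3\leq k\leq d^{1/5}/12$.
\end{cor}
\begin{proof}
Let $p\geq3$ be the largest prime with $2p^5\leq d$. By Bertrand's postulate, $p>(d/64)^{1/5}$, so $2p>\frac34d^{1/5}$. Apply Theorem~\ref{thm:main}, Proposition~\ref{prop:maltsev}, and Example~\ref{ex:cohomological}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} does not decide whether each fixed tractable template is solved at some level that depends on the template. It shows that such a level must grow polynomially with the domain. Nor does it exclude uniform algorithms of a different kind. Our instances come from a compactness argument and we give no bound on their size. We have not tried to optimise the exponent $1/5$.
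\end{rem}

\section{Skeletons from a single solution}
\label{sec:skeleton}

This section reduces the task of fooling $\SLA_{k,t}$ to that of finding one $\Z_{(p)}$-solution of a family of cosets.

Let $\Sigma$ be a finite set, let $\Gamma_s$ be a finite $p$-group for each $s\in\Sigma$, and let $H$ be a subgroup of $\prod_{s\in\Sigma}\Gamma_s$. For $U\subseteq\Sigma$, the group $H$ acts on $\prod_{s\in U}\Gamma_s$ by left multiplication. The stabiliser of every point is the normal subgroup $N_U=\{h\in H:h|_U=1\}$.

\begin{defn}
A \emph{coset system} of depth $r$ over $H$ is an $r$-family $\cC$ on $\Sigma$ in which each $\cC(U)$ is an $H$-orbit in $\prod_{s\in U}\Gamma_s$. It is \emph{integral} if it has a $\Z$-solution.
\end{defn}

The restriction maps of a coset system are equivariant maps between orbits. Hence, they are onto, and the uniform distributions on the sets $\cC(U)$ form a solution, which we call the \emph{uniform solution}. The next lemma uses the device of combining coprime denominators from~\cite{BG17,LP25}.

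\begin{lem}
\label{lem:integral}
A coset system with a $\Z_{(p)}$-solution is integral.
\end{lem}
\begin{proof}
Let $\nu$ be a $\Z_{(p)}$-solution, with a common denominator $n$ prime to $p$. The uniform solution $\mu$ has common denominator $|H|$, a power of $p$. Take integers $a,b$ with $an+b|H|=1$. Then $an\nu+b|H|\mu$ is a $\Z$-solution.
\end{proof}

For $\sigma\in\cC(U_0)$, put $\cC^\sigma(U)=\{x|_U:x\in\cC(U\cup U_0),\ x|_{U_0}=\sigma\}$.

\begin{lem}[Skeleton Lemma]
\label{lem:skeleton}
Let $\cC$ be an integral coset system of depth $r$ over $H$, and let $\sigma\in\cC(U_0)$ with $|U_0|\leq k\leq r$. Then $\cC^\sigma$ is an integral coset system of depth $r-k$ over $N_{U_0}$.
\end{lem}
\begin{proof}
The extensions of $\sigma$ in $\cC(U\cup U_0)$ form one $N_{U_0}$-orbit, so $\cC^\sigma$ is a coset system. Let $\lambda$ be a $\Z$-solution of $\cC$. For each $\tau\in\cC(U_0)$, choose $h_\tau\in H$ with $h_\tau\tau=\sigma$, and set
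\[
\lambda^\sigma_U=\sum_{x\in\cC(U\cup U_0)}\lambda_{U\cup U_0}(x)\,\big(h_{x|_{U_0}}x\big)\big|_U\ \in\Z[\cC^\sigma(U)].
\]
This element has mass one. For $U'\subseteq U$, the restriction of $h_{x|_{U_0}}x$ to $U'$ depends only on $x|_{U'\cup U_0}$. Hence, $\lambda^\sigma_U$ restricts to $\lambda^\sigma_{U'}$.
\end{proof}

When $r\geq2k$ we have $\lambda^\sigma_{U_0}=\sigma$, so the solutions $\lambda^\sigma$ are the columns of skeletal matrices. No division was needed to pin $\sigma$. The semidefinite part is supplied by a non-abelian version of the argument of Grigoriev~\cite{Grigoriev01} and Schoenebeck~\cite{Schoenebeck08}.

\begin{lem}
\label{lem:psd}
Let $\cC$ be a coset system of depth at least $2k$ over $H$. For $|U|,|U'|\leq k/2$ and real functions $g$ on $\cC(U)$ and $g'$ on $\cC(U')$, let $\langle g,g'\rangle$ be the average of $g(x|_U)g'(x|_{U'})$ over $x\in\cC(U\cup U')$. Then $\langle\cdot,\cdot\rangle$ is a positive semidefinite kernel.
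\end{lem}
\begin{proof}
For $x$ in $\cC$ with domain containing $U$, define $g^x\in L^2(H)$ by $g^x(h)=g(hx|_U)$. Then $\langle g,g'\rangle=\langle g^x,g'^x\rangle_{L^2(H)}$ for every $x\in\cC(U\cup U')$. Replacing $x$ by $nx$, for $n\in H$, applies the right translation by $n$ to $g^x$.

For an irreducible complex character $\chi$ of $H$, let $\Pi_\chi$ be the projection of $L^2(H)$ onto the corresponding isotypic component. Right translations are unitary and commute with $\Pi_\chi$, and those by elements of $\ker\chi$ fix its image pointwise. As $g^x$ is invariant under the normal subgroup $N_U$, we have $\Pi_\chi g^x=0$ unless $N_U\leq\ker\chi$. So we may discard every $\chi$ for which there is no set $U_\chi$ with $|U_\chi|\leq k/2$ and $N_{U_\chi}\leq\ker\chi$.

For each remaining $\chi$, fix such a set and some $x_\chi\in\cC(U_\chi)$. Put $g_\chi=\Pi_\chi g^x$, where $x\in\cC(U\cup U_\chi)$ extends $x_\chi$. Two choices of $x$ differ by an element of $N_{U_\chi}$, so $g_\chi$ is well defined. The number $\langle\Pi_\chi g^x,\Pi_\chi g'^x\rangle_{L^2(H)}$ does not depend on $x\in\cC(U\cup U')$. Computing it with an extension of $x_\chi$ in $\cC(U\cup U'\cup U_\chi)$ shows that it equals $\langle g_\chi,g'_\chi\rangle_{L^2(H)}$. Therefore, $\langle g,g'\rangle=\sum_\chi\langle g_\chi,g'_\chi\rangle_{L^2(H)}$.
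\end{proof}

We now transport these solutions. A \emph{labelling} of a finite set $X$ gives each $v\in X$ an index $s(v)\in\Sigma$ and a map $\val_v:\Gamma_{s(v)}\to A$. The \emph{image} of a coset system $\cC$ is the $k$-family
\[
\cS_\cC(U)=\big\{(\val_v(x_{s(v)}))_{v\in U}:x\in\cC(s(U))\big\}.
\]

\begin{prop}
\label{prop:transfer}
If $\cC$ is an integral coset system of depth at least $(t+2)k$, then $\cS_\cC$ is $t$-stable for every labelling.
\end{prop}
\begin{proof}
We use induction on $t$. For $t=0$, take the images of the uniform solution and of a $\Z$-solution. The first is a Lasserre solution by Lemma~\ref{lem:psd}, and its support is all of $\cS_\cC$.

For $t>0$, take $\cS'=\cS_\cC$. Each $\sigma\in\cS_\cC(U)$ is the image of some $\hat\sigma\in\cC(s(U))$, and $\cS_\cC[\sigma]$ contains the image of $\cC^{\hat\sigma}$. That image is $(t-1)$-stable by Lemma~\ref{lem:skeleton} and the induction hypothesis.
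\end{proof}

\section{A boundary that cannot be filled}
\label{sec:obstruction}

In this section we describe the structure that the constraints of $\A_p$ will encode, and we show that it detects a map $\partial D\to S^3$.

\subsection{Fermat quotients}

The following constructions take a pointed set $\Omega$ and are functorial for maps that preserve the base point. We apply them degreewise to pointed simplicial sets. The base point is always identified with $0$.

Let $V(\Omega)$ be the free $\Z_{p^2}$-module on $\Omega\setminus\{*\}$. Let $P(\Omega)$ be the polynomial ring over $\F_p$ with variables $\Omega\setminus\{*\}$, and let $P_j(\Omega)$ be its part of degree $j$. The reduction of $e\in V(\Omega)$ modulo $p$ is a linear form $\bar e\in P_1(\Omega)$. For $e=\sum_ye_yy$, define
\[
W(e)=\frac1p\Big(\Big(\sum_ye_yy\Big)^p-\sum_ye_yy^p\Big)\in P_p(\Omega).
\]
Here the expression is computed with integer lifts of the $e_y$ and then reduced modulo $p$. The result does not depend on the lifts, $W$ is natural in $\Omega$, and $W(y)=0$ for $y\in\Omega$. With the integer form $C(\alpha,\beta)=((\alpha+\beta)^p-\alpha^p-\beta^p)/p$, we have
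\begin{align}
\label{eq:carry}
W(e+e')=W(e)+W(e')+C(\bar e,\bar e').
\end{align}

Let $Q(\Omega)=P_{p-1}(\Omega)\otimes P_1(\Omega)$, and let $\mul:Q(\Omega)\to P_p(\Omega)$ be multiplication. Put
\[
E(\Omega)=\{(e,q)\in V(\Omega)\times Q(\Omega):\mul(q)=W(e)\},
\]
and define $\eta:\Omega\to E(\Omega)$ by $\eta(y)=(y,0)$. To apply Section~\ref{sec:skeleton}, we factor $\eta$ through a group.

\begin{lem}
\label{lem:group}
There are a functor $\cG$ from finite pointed sets to finite $p$-groups and natural maps of sets $\psi:\Omega\to\cG(\Omega)$ and $\rho:\cG(\Omega)\to E(\Omega)$ such that $\psi(*)=1$ and $\rho\circ\psi=\eta$.
\end{lem}
\begin{proof}
Adjoin a variable $\xi$ of degree one to $P(\Omega)$. Let $\widetilde Q$ be the tensor product of the part of degree $p-1$ of $P(\Omega)[\xi]$ with $P_1(\Omega)$. The set $V(\Omega)\times\widetilde Q$ is a finite $p$-group under
\[
(e,\varphi)(e',\varphi')=\big(e+e',\ \varphi(\xi+\bar e')+\varphi'(\xi)\big).
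\]
Let $\cG(\Omega)$ consist of the pairs with $\mul(\varphi)=W(e)+C(\xi,\bar e)$. It contains the identity $(0,0)$. It is closed under products, by~\eqref{eq:carry} and the identity
\[
C(\xi+\bar e',\bar e)+C(\xi,\bar e')=C(\bar e,\bar e')+C(\xi,\bar e+\bar e').
\]
So it is a subgroup. Write $C(\alpha,\beta)=C_1(\alpha,\beta)\beta$, and note that $C_1(0,\beta)=0$. Then $\psi(y)=(y,C_1(\xi,y)\otimes y)$ and $\rho(e,\varphi)=(e,\varphi(0))$ have the required properties.
\end{proof}

\subsection{The obstruction}

\begin{lem}
\label{lem:acyclic}
$P_j(Y)$ is acyclic for $2\leq j<p$, and $Q(Y)$ is acyclic.
\end{lem}
\begin{proof}
The homotopy of $P_1(Y)$ is the reduced homology of $S^3$. By the K\"unneth formula, the homotopy of $P_1(Y)^{\otimes j}$ is one copy of $\F_p$ in degree $3j$. As $3$ is odd, the symmetric group acts on it by the sign. For $j<p$, taking coinvariants is exact, so the module of coinvariants $P_j(Y)$ is acyclic when $j\geq2$. The claim for $Q(Y)$ follows from the case $j=p-1$ and the K\"unneth formula.
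\end{proof}

\begin{prop}
\label{prop:obstruction}
There is a continuous map $f:\partial D\to S^3$ such that, for every grid triangulation $\D$, the simplicial map $\eta\circ f:\partial\D\to E(Y)$ does not extend to $\D$.
\end{prop}
\begin{proof}
Let $S_j=\SP^j(Y)$, whose simplices are multisets $\{y_1,\dots,y_j\}$ of simplices of $Y$. Adding base points gives inclusions $Y=S_1\subseteq S_2\subseteq\cdots$, and $\F_p[S_j]/\F_p[S_{j-1}]=P_j(Y)$. By Theorem~\ref{thm:nakaoka}, $H_i(S_p,Y;\F_p)$ vanishes for $i<m$ and not for $i=m$. By Theorem~\ref{thm:serre}, some $\kappa\in\pi_m(S_p,Y)$ has a nonzero image $[\kappa]\in H_m(S_p,Y;\F_p)$. Let $f$ represent the boundary $\partial\kappa\in\pi_{m-1}(S^3)$.

Write $V$, $P_j$, and $Q$ for the values of these functors on $Y$. Since $W$ vanishes on $Y\subseteq V$, its linear extension $\F_p[V]/\F_p[Y]\to P_p$ induces a map $W_*:H_m(V,Y;\F_p)\to\pi_m(P_p)$. Let $\iota:S_p\to V$ send $\{y_1,\dots,y_p\}$ to $y_1+\dots+y_p$. It is the identity on $Y$.

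\medskip
\noindent\textbf{Claim:} $W_*\iota_*[\kappa]\neq0$.
\medskip

\noindent
For $2\leq j\leq p$, let $\varepsilon_j:\F_p[S_p]/\F_p[Y]\to P_j$ send $\{y_1,\dots,y_p\}$ to the $j$-th elementary symmetric polynomial in $y_1,\dots,y_p$. Let $\Theta_j:P_j\to P_p$ be the linear map given on monomials by
\[
\Theta_j(y_1\cdots y_j)=\sum_{\substack{n_1,\dots,n_j\geq1\\ n_1+\dots+n_j=p}}\frac{(p-1)!}{n_1!\cdots n_j!}\,y_1^{n_1}\cdots y_j^{n_j}.
\]
Both maps are simplicial, and the multinomial theorem gives $W\circ\iota=\sum_{j=2}^p\Theta_j\circ\varepsilon_j$. By Lemma~\ref{lem:acyclic}, the terms with $j<p$ induce zero on homotopy groups. The map $\Theta_p$ is multiplication by the unit $(p-1)!$. The map $\varepsilon_p$ is the quotient by $\F_p[S_{p-1}]/\F_p[Y]$, which is filtered by the acyclic modules $P_2,\dots,P_{p-1}$. So $\varepsilon_p$ induces an isomorphism, and the claim follows.

\medskip
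Suppose that $(e,q):\D\to E(Y)$ extends $\eta\circ f$. We have $\pi_m(V)=\widetilde H_m(S^3;\Z_{p^2})=0$, so the boundary map $\pi_m(V,Y)\to\pi_{m-1}(Y)$ is injective. Hence, $e:(\D,\partial\D)\to(V,Y)$ represents $\iota_*\kappa$. By the claim, the map $\F_p[\D]/\F_p[\partial\D]\to P_p$ induced by $W\circ e$ is nonzero on $\pi_m$. But $W\circ e=\mul\circ\, q$, and $q$ vanishes on $\partial\D$. So this map factors through the acyclic module $Q$, a contradiction.
\end{proof}

\section{Filling the boundary with signed maps}
\label{sec:signed}

We now show that every $f:\partial D\to S^3$ can be filled by signed combinations of maps, provided that only $r<2p/3$ points are inspected at a time. In this section, $\Lambda=\Z_{(p)}$.

\subsection{Signed fields}

Extend $f$ to a neighbourhood of $\partial D$ by radial projection. For an open set $O\subseteq D$, let $\cE(O)$ be the set of continuous maps $O\to S^3$ that agree with this extension near $O\cap\partial D$. For a finite set $T\subseteq D$, let $\cE_T$ be the set of germs at $T$ of such maps. Then $\cE_T=\prod_{x\in T}\cE_x$, and $\cE_x$ has one element if $x\in\partial D$. We shall repeatedly use the following fact.
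\begin{itemize}
\item[$(\ast)$] Two elements of $\Lambda[\cE(O)]$ with the same restriction to a finite set $T\subseteq O$ have the same restriction to some neighbourhood of $T$.
\end{itemize}

\begin{defn}
An \emph{$r$-field} is a collection of elements $\phi_T\in\Lambda[\cE_T]$ of mass one, indexed by the sets $T\subseteq D$ with $|T|\leq r$, that is compatible with restriction and is \emph{locally represented}. The latter means that each such $T$ has an open neighbourhood $O$ and an element $\nu\in\Lambda[\cE(O)]$ with $\phi_{T'}=\nu|_{T'}$ for all $T'\subseteq O$ with $|T'|\leq r$.
\end{defn}

Let $\Conf_j(O)\subseteq O^j$ be the space of tuples of distinct points. Let $\sL$ be the sheaf on $\R^m$ whose stalk at $x$ consists of the $\Lambda$-linear combinations of mass zero of germs at $x$ of continuous maps to $S^3$. We write $\sL^{\boxtimes j}$ for its external tensor power. The following lemma is proved in Appendix~\ref{app:vanishing}.

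\begin{lem}
\label{lem:vanishing}
$H^i_c(\Conf_j(\R^m);\sL^{\boxtimes j})=0$ for $0<i<m-3j$.
\end{lem}

\begin{prop}
\label{prop:field}
If $3r<2p$, then an $r$-field exists.
\end{prop}
\begin{proof}
A $0$-field exists trivially. We extend a $(j-1)$-field $\phi$ to a $j$-field, for $1\leq j\leq r$. For $\bx\in D^j$, let $T(\bx)$ be the set of its entries. Let $\mathscr A$ be the sheaf on $D^j$ whose sections are the functions $\bx\mapsto a(\bx)\in\Lambda[\cE_{T(\bx)}]$ that are locally of the form $\bx\mapsto\nu|_{T(\bx)}$, for some open set $O$ and $\nu\in\Lambda[\cE(O)]$. By~$(\ast)$, its stalk at $\bx$ is $\Lambda[\cE_{T(\bx)}]$. Put
\begin{align*}
\mathscr T_\bx&=\{a\in\mathscr A_\bx:a|_{T}=\phi_{T}\text{ for all }T\subseteq T(\bx)\text{ with }|T|<j\},\\
\mathscr K_\bx&=\{a\in\mathscr A_\bx:a|_{T}=0\text{ for all }T\subseteq T(\bx)\text{ with }|T|<j\}.
\end{align*}
These conditions concern the restrictions to the sets $\{x_i:i\in I\}$, for the proper subsets $I$ of $\{1,\dots,j\}$. By~$(\ast)$ and the local representations of $\phi$, a section that satisfies one of them at $\bx$ satisfies it near $\bx$. So $\mathscr T$ and $\mathscr K$ are subsheaves of $\mathscr A$.

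Every stalk of $\mathscr T$ is nonempty. If $|T(\bx)|<j$, its only element is $\phi_{T(\bx)}$. If $T=T(\bx)$ has $j$ elements, fix a germ $g\in\cE_T$ and consider
\[
a=\sum_{S\subsetneq T}(-1)^{j-1-|S|}\,\phi_S\otimes g|_{T\setminus S}.
\]
When $a$ is restricted to $T\setminus\{x\}$, the terms for $S\not\ni x$ and $S\cup\{x\}$ cancel, and only $\phi_{T\setminus\{x\}}$ remains. So $a\in\mathscr T_\bx$. Thus, $\mathscr T$ is a torsor under $\mathscr K$.

If $\bx$ has a repeated entry or an entry in $\partial D$, then forgetting that entry does not change $\mathscr A_\bx$, so $\mathscr K_\bx=0$. At all other points, $\mathscr K_\bx=\bigotimes_i\sL_{x_i}$. After identifying the interior of $D$ with $\R^m$, we see that $\mathscr K$ is the extension by zero of $\sL^{\boxtimes j}$ from $\Conf_j(\R^m)$. As $D^j$ is compact and $m-3j>1$, Lemma~\ref{lem:vanishing} gives
\[
H^1(D^j;\mathscr K)=H^1_c(\Conf_j(\R^m);\sL^{\boxtimes j})=0.
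\]
Hence, $\mathscr T$ has a global section $a$. Since $j<p$, we may average $a$ over the permutations of the $j$ coordinates, and so assume that $a(\bx)$ depends only on $T(\bx)$. For $|T(\bx)|=j$, set $\phi_{T(\bx)}=a(\bx)$. The same equation already holds when $|T(\bx)|<j$.

The extended collection is compatible with restriction. To see that it is locally represented, let $1\leq|T|\leq j$ and choose $\nu$ with $\nu|_T=\phi_T$. The sections $a$ and $\bx\mapsto\nu|_{T(\bx)}$ agree at each of the finitely many points of $T^j$. So they agree on $O^j$ for some neighbourhood $O$ of $T$, as required.
\end{proof}

\subsection{From fields to coset systems}

For a grid triangulation $\D$, let $\Sigma$ be the set of its nondegenerate simplices. Let $Y_0\subseteq Y$ be a finite pointed simplicial subset that contains $f(\partial\D)$, and write $\cG=\cG(Y_0)$. We put $\Gamma_s=\cG_{\dim s}$ for $s\in\Sigma$, and we let $H\leq\prod_s\Gamma_s$ be the group of simplicial maps $\D\to\cG$ that are trivial on $\partial\D$. An element of $\prod_{s\in U}\Gamma_s$ is \emph{admissible} if it is the restriction of a simplicial map $\mathbf K\to\cG$ that agrees with $\psi\circ f$ on $\mathbf K\cap\partial\D$, for some subcomplex $\mathbf K$ containing $U$.

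\begin{prop}
\label{prop:cosets}
If $3r<2p$, then $\D$ and $Y_0$ can be chosen so that there is an integral coset system of depth $r$ over $H$ all of whose members are admissible.
\end{prop}
\begin{proof}
Take an $r$-field $\phi$. For each $\bx\in D^r$, choose a local representation $(O,\nu)$ at $T(\bx)$. Choose also a set $K\subseteq O$ that is a neighbourhood of $T(\bx)$ in $D$ and a finite union of pairwise disjoint closed boxes, with rational corners and sides shorter than $1$. By compactness, there are finitely many of these pairs $(K_\alpha,\nu_\alpha)$ such that the interiors of the sets $K_\alpha^r$ cover $D^r$. There is $\delta>0$ such that the following hold for every $T\subseteq D$ with $|T|\leq r$.
\begin{enumerate}
\item[(i)] The $\delta$-neighbourhood of $T$ lies in some $K_\alpha$.
\item[(ii)] If $T\subseteq K_\alpha\cap K_\beta$, then $\nu_\alpha$ and $\nu_\beta$ are defined and agree on the $\delta$-neighbourhood of $T$.
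\end{enumerate}
Both follow from the Lebesgue number lemma. For~(ii), it is applied to the compact set $(K_\alpha\cap K_\beta)^r$, using~$(\ast)$ and $\nu_\alpha|_T=\phi_T=\nu_\beta|_T$.

Choose $\D$ so that every $K_\alpha$ is a subcomplex and every simplex has diameter less than $\delta$. Choose a finite connected $Y_0$ that contains the base point, $f(\partial\D)$, and $g(K_\alpha)$ for all $\alpha$ and $g\in\supp(\nu_\alpha)$.

Let $U\subseteq\Sigma$ with $|U|\leq r$. Picking a point in each simplex of $U$, we see from~(i) that $U$ lies in some $K_\alpha$. Let $\nu_U$ be the image of $\nu_\alpha$ under $g\mapsto(\psi(g(s)))_{s\in U}$. By~(ii), it does not depend on $\alpha$. Hence, the elements $\nu_U$ have mass one and are compatible with restriction.

\medskip
\noindent\textbf{Claim:} For $g,g'\in\supp(\nu_\alpha)$, some $h\in H$ satisfies $\psi\circ g'=h\cdot(\psi\circ g)$ on $K_\alpha$.
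\medskip

\noindent
The pointwise product $h_0=(\psi\circ g')(\psi\circ g)^{-1}$ is trivial on $K_\alpha\cap\partial\D$. So it extends to $K_\alpha\cup\partial\D$, trivially on $\partial\D$. Its values lie in the identity component of $\cG$, because $Y_0$ is connected and $\psi(*)=1$. No box of $K_\alpha$ meets two opposite facets of $D$, so each box meets $\partial D$ in an empty or contractible set. Therefore, $K_\alpha\cup\partial\D$ deformation retracts onto the union of $\partial\D$ and finitely many points, and $h_0$ is null-homotopic. As $\cG$ is a Kan complex, $h_0$ extends to $\D$. This proves the claim.

\medskip
By the claim, the nonempty set $\supp(\nu_U)$ lies in a single $H$-orbit, which we call $\cC(U)$. Its members are restrictions of maps $h\cdot(\psi\circ g)$, so they are admissible. For $U'\subseteq U$, the restriction of $\cC(U)$ to $U'$ is an orbit containing $\supp(\nu_{U'})$, so it equals $\cC(U')$. Thus, $\cC$ is a coset system with a $\Z_{(p)}$-solution, and Lemma~\ref{lem:integral} applies.
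\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

The sets $E(\Omega)$ can be very large. Our last step is to encode their elements by many variables over the small domain of $\A_p$.

Let $\Omega$ be a finite pointed set. Below, $\tau,\tau'$ range over the functions $\Omega\to\Z_{p^2}$, and $u,v,v',w$ over the functions $\Omega\to\F_p$, all vanishing at the base point. For $e\in V(\Omega)$, put $e(\tau)=\sum_ye_y\tau(y)$. For $q\in Q(\Omega)$, let $q(u;v)$ be obtained by evaluating the first tensor factor at $u$ and the second at $v$. Let $u^p:\Omega\to\Z_{p^2}$ be the pointwise $p$-th power of $u$.

The \emph{gadget} for $\Omega$ has the following variables, listed with the values that \emph{encode} a pair $(e,q)$:
\begin{align*}
\vx[\tau]&\mapsto e(\tau)\in B,\\
\vz[u,v]&\mapsto\big(\bar e(u),\bar e(v),q(u;v)\big)\in Z,\\
\vz_j[u,w,v]&\mapsto\Big(\bar e(u),\bar e(w),\bar e(v),\ q(u;v)+\sum_{i=0}^{j-1}q(w+iu;v)\Big)\in Z_j\qquad(0\leq j\leq p).
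\end{align*}
Its constraints are:
\begin{enumerate}
\item[$(c_1)$] $\mathsf{Add}(\vx[\tau],\vx[\tau'],\vx[\tau+\tau'])$;
\item[$(c_2)$] $\mathsf{Link}(\vz[u,v],\vx[\tau],\vx[\tau'])$, whenever $\tau\equiv u$ and $\tau'\equiv v$ modulo $p$;
\item[$(c_3)$] $\mathsf{Lin}(\vz[u,v],\vz[u,v'],\vz[u,v+v'])$;
\item[$(c_4)$] $\mathsf{Start}(\vz[u,v],\vz_0[u,w,v])$, $\mathsf{End}(\vz_p[u,w,v])$, and\\ $\mathsf{Step}_j(\vz_j[u,w,v],\vz[w+ju,v],\vz_{j+1}[u,w,v])$ for $0\leq j<p$;
\item[$(c_5)$] $\mathsf{Diag}(\vz[u,u],\vx[u^p])$.
\end{enumerate}

\begin{lem}
\label{lem:gadget}
The solutions of the gadget for $\Omega$ are exactly the encodings of the elements of $E(\Omega)$. Such an element is determined by the values of the variables $\vx[\tau]$ and $\vz[u,v]$.
\end{lem}
\begin{proof}
The constraints $(c_1)$ say that the values of the $\vx[\tau]$ are additive in $\tau$, that is, that they equal $e(\tau)$ for a unique $e\in V(\Omega)$. Given this, $(c_2)$ says that the value of $\vz[u,v]$ is $(\bar e(u),\bar e(v),q(u;v))$ for some function $q$. Then $(c_3)$ says that $q$ is linear in $v$. The constraints $(c_4)$ force the listed values of the variables $\vz_j$, and they can be satisfied exactly when $q(u;v)+\sum_{i\in\F_p}q(w+iu;v)=0$ for all $u,w,v$. By Lemma~\ref{lem:forms}, $(c_3)$ and $(c_4)$ together say that $q$ is given by an element of $Q(\Omega)$, which is unique.

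By the definition of $W$, we have $p\,W(e)(u)=\bar e(u)^p-e(u^p)$ in $\Z_{p^2}$. So $(c_5)$ says that $q(u;u)=W(e)(u)$ for all $u$. As forms of degree $p$ are determined by their values, this means that $\mul(q)=W(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=(t+2)k$, so that $3r<2p$. Take $f$ from Proposition~\ref{prop:obstruction}, and take $\D$, $Y_0$, and $\cC$ from Proposition~\ref{prop:cosets}. The instance $\X$ contains, for each $s\in\Sigma$, a copy of the gadget for the set $(Y_0)_{\dim s}$. We mark its variables with a superscript $s$. We add two kinds of constraints.
\begin{enumerate}
\item[$(c_6)$] For each face $s'=d_is$ of a simplex $s\in\Sigma$, the equalities $\vx^{s'}[\tau]=\vx^s[\tau\circ d_i]$ and $\vz^{s'}[u,v]=\vz^s[u\circ d_i,v\circ d_i]$.
\item[$(c_7)$] For each $s$ in $\partial\D$, the unary constraints that fix the gadget of $s$ to the encoding of $\eta(f(s))$.
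\end{enumerate}
By Lemma~\ref{lem:gadget}, an assignment that satisfies all gadgets gives an element of $E(Y_0)_{\dim s}$ for each $s\in\Sigma$. The constraints $(c_6)$ say that these elements commute with faces, and $(c_7)$ says that they agree with $\eta\circ f$ on $\partial\D$. So a solution of $\X$ would extend $\eta\circ f$ to a simplicial map $\D\to E(Y_0)\subseteq E(Y)$. By Proposition~\ref{prop:obstruction}, $\X$ is unsatisfiable.

We label a variable of the gadget of $s$ with the index $s$ and with the map that sends $\gamma\in\Gamma_s$ to the value of that variable in the encoding of $\rho(\gamma)$. The map $\rho$ is simplicial and $\rho\circ\psi=\eta$. Hence, an admissible element with domain $U$ yields values that satisfy every constraint among the gadgets of the simplices in $U$. It follows that the image $\cS_\cC$ consists of partial homomorphisms from $\X$ to $\A_p$. By Proposition~\ref{prop:transfer}, it is $t$-stable. Therefore, $\SLA_{k,t}$ accepts $\X$.
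\end{proof}

\begin{rem}
The same proof applies to coset constraints over a finite $p$-group, without a bound on its order. Take $\Gamma=\cG_m$, in which each $\Gamma_s$ embeds by degeneracies, and use the simplices themselves as variables. The face constraints are subgroups of $\Gamma^2$, and the boundary constraints are one-element cosets. A solution composed with $\rho$ would contradict Proposition~\ref{prop:obstruction}, while $\cC$ shows that $\SLA_{k,t}$ accepts.
\end{rem}

\appendix

\section{Proof of Lemma~\ref{lem:vanishing}}
\label{app:vanishing}

All sheaves are sheaves of $\Lambda$-modules. The stalks of $\sL$ are free, so $\sL$ is flat. We first show that tensoring with $\sL$ shifts cohomology by the dimension of the sphere.

\begin{lem}
\label{lem:shift}
For every sheaf $\mathscr S$ on an open set $O\subseteq\R^m$ and every $i\geq1$, we have $H^i_c(O;\sL\otimes\mathscr S)\cong H^{i+3}_c(O;\mathscr S)$.
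\end{lem}
\begin{proof}
For an open set $O'$, consider the simplicial set whose $n$-simplices are the continuous maps $O'\times\Delta^n\to S^3$. Take its chains modulo degenerate simplices, keeping only the chains of mass zero in degree $0$, and sheafify. This gives a complex of sheaves $\mathscr N_\bullet$ with free stalks and $\mathscr N_0=\sL$. When $O'$ is a ball, the maps that do not depend on the first argument give a homotopy equivalence from $Y$ to this simplicial set. So the only nonzero homology sheaf of $\mathscr N_\bullet$ is the constant sheaf $\Lambda$ in degree $3$. By universal coefficients, the only homology sheaf of $\mathscr C_\bullet=\mathscr N_\bullet\otimes\mathscr S$ is $\mathscr S$ in degree $3$.

We claim that $\mathscr C_n$ is c-soft for $n\geq1$. Let $v_0$ be the first vertex of $\Delta^n$. For a continuous function $\beta:O\to[0,1]$, send a simplex $g$ to
\[
(x,u)\mapsto g\big(x,(1-\beta(x))v_0+\beta(x)u\big).
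\]
This preserves degenerate simplices, because the degeneracy maps between standard simplices are affine and preserve the first vertex. So it defines an endomorphism of the sheaf $\mathscr N_n$, and hence of $\mathscr C_n$. It is the identity where $\beta$ is locally $1$. It is zero where $\beta$ is locally $0$, since the resulting simplex is degenerate there. A section over a compact set can therefore be extended to a neighbourhood and cut off. This proves the claim, so $H^i_c(O;\mathscr C_n)=0$ for $i,n\geq1$.

Let $\mathscr Z_n$ and $\mathscr B_n$ be the cycles and boundaries of $\mathscr C_\bullet$. They are equal for $n\neq3$, and $\mathscr Z_0=\mathscr C_0$. The exact sequences $0\to\mathscr Z_{n+1}\to\mathscr C_{n+1}\to\mathscr B_n\to0$ give $H^i_c(\mathscr B_n)\cong H^{i+1}_c(\mathscr Z_{n+1})$ for $i\geq1$. Hence, $H^i_c(\mathscr C_0)\cong H^{i+3}_c(\mathscr Z_3)$. Also, $H^i_c(\mathscr B_3)\cong H^{i+m}_c(\mathscr B_{3+m})=0$ for $i\geq1$, since $O$ has cohomological dimension $m$. Therefore, $H^{i+3}_c(\mathscr Z_3)\cong H^{i+3}_c(\mathscr Z_3/\mathscr B_3)=H^{i+3}_c(\mathscr S)$.
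\end{proof}

We prove Lemma~\ref{lem:vanishing} in a form that is suitable for induction.

\begin{lem*}[Lemma~\ref{lem:vanishing}, strengthened]
Let $O$ be the complement of a finite set in $\R^m$, and let $\sW$ be a locally constant sheaf on $\Conf_j(O)$. Then $H^i_c(\Conf_j(O);\sL^{\boxtimes j}\otimes\sW)=0$ for $0<i<m-3j$.
\end{lem*}
\begin{proof}
For $j=0$ the space is a point. Let $j\geq1$ and $b=m-3(j-1)$. Let $\pi:\Conf_j(O)\to O$ keep the last point, and let $\varpi:\Conf_j(O)\to\Conf_{j-1}(O)$ forget it. Put $\mathscr J=\varpi^{-1}\sL^{\boxtimes(j-1)}\otimes\sW$, so that $\sL^{\boxtimes j}\otimes\sW=\pi^{-1}\sL\otimes\mathscr J$.

The fibre of $\pi$ over $x$ is $\Conf_{j-1}(O\setminus\{x\})$. By base change and the induction hypothesis, $R^n\pi_!\mathscr J=0$ for $0<n<b$. By the projection formula, $R^n\pi_!(\pi^{-1}\sL\otimes\mathscr J)=\sL\otimes R^n\pi_!\mathscr J$. For $0<i<b-3$, the Leray spectral sequences and Lemma~\ref{lem:shift} give
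\begin{align*}
H^i_c(\Conf_j(O);\pi^{-1}\sL\otimes\mathscr J)&\cong H^i_c(O;\sL\otimes\pi_!\mathscr J)\\
&\cong H^{i+3}_c(O;\pi_!\mathscr J)\cong H^{i+3}_c(\Conf_j(O);\mathscr J).
\end{align*}

The map $\varpi$ is a fibre bundle~\cite{FN62} whose fibre is the complement of a finite set in $\R^m$. This fibre is simply connected. Its compactly supported cohomology with constant coefficients vanishes outside degrees $1$ and $m$. So the sheaves $R^n\varpi_!\sW$ are locally constant, and they vanish for $n\notin\{1,m\}$. As $i+3<m$, the projection formula and the Leray spectral sequence give
\[
H^{i+3}_c(\Conf_j(O);\mathscr J)\cong H^{i+2}_c\big(\Conf_{j-1}(O);\sL^{\boxtimes(j-1)}\otimes R^1\varpi_!\sW\big).
\]
Since $0<i+2<b$, the last group vanishes by the induction hypothesis.
\end{proof}

\section{Proof of Lemma~\ref{lem:forms}}
\label{app:forms}

Forms of degree $p-1$ satisfy the condition by~\eqref{eq:powersum}. Conversely, suppose that $g$ satisfies it, and write $g$ as a polynomial of degree less than $p$ in each variable. Let $\Delta_ug(w)=g(w+u)-g(w)$. Since $(\xi-1)^{p-1}=1+\xi+\dots+\xi^{p-1}$ over $\F_p$, the condition says that $\Delta_u^{p-1}g$ is the constant $-g(u)$. Hence, $\Delta_v\Delta_u^{p-1}g=0$ for all $u$ and $v$.

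Assume that $g$ has degree at least $p$, and let $g_0$ be its homogeneous part of highest degree. Comparing the terms of highest degree gives $\partial_v\partial_u^{p-1}g_0=0$, where $\partial_u$ is the directional derivative. We have $\partial_u^{p-1}=\sum_{|\alpha|=p-1}\binom{p-1}{\alpha}u^\alpha\partial^\alpha$. The multinomial coefficients are nonzero modulo $p$, and the functions $u\mapsto u^\alpha$ are linearly independent. So all partial derivatives of $g_0$ of order $p$ vanish.

Take a monomial $w^\beta$ of $g_0$ and $\gamma\leq\beta$ with $|\gamma|=p$. All exponents are less than $p$, so $w^{\beta-\gamma}$ has a nonzero coefficient in $\partial^\gamma g_0$, a contradiction. Therefore, $g$ has degree at most $p-1$, and~\eqref{eq:powersum} turns the condition into $g=g^{\mathrm{top}}$. \qed

\end{document}
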